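\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Reach of Undominated Strategies:\\
A Characterization and Optimal Scheduling Mechanisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{minipage}{0.9\textwidth}\scriptsize
``\dots and that which you cannot turn to good, so to order it that it be
not very bad.''\par
--- Sir Thomas More, \emph{Utopia}, Book 1.
\end{minipage}

\begin{abstract}
We characterize the goals that can be implemented in undominated
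strategies with arbitrarily small error. For agents with finitely many
private types, they are exactly the goals that admit a Bayesian mechanism
for every system of beliefs. With payments, it suffices to test one
circulation of types per agent at a time. We use this test to schedule $n$
unrelated machines with approximation ratio $O(n/\log n)$, which is optimal.
\end{abstract}

\section{Introduction}

\subsection{Undominated Strategies}

Suppose that a designer assumes only that agents avoid dominated
strategies. What can she achieve? The question goes back to B\"orgers
\cite{Bor} and Jackson \cite{Jac}. Jackson showed that, in a finite
mechanism, a single-valued goal can be implemented in this way only if it
is strategy-proof. But most goals, including approximation guarantees,
accept many outcomes, and for these no general answer has been available.
Carroll \cite{Car} identified an obstacle: exact implementation may need
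arbitrarily many messages, even with two agents and two types each.

There are several partial answers. Yamashita \cite{Yam} derived necessary
conditions from chains of dominating strategies. Mukherjee, Muto,
Ramaekers and Sen \cite{MMRS} implemented the Pareto correspondence, and
\cite{MMR} gives a characterization for agents with a preference for
honesty. Babaioff, Lavi and Pavlov \cite{BLP} used undominated strategies
for computational purposes, and Li and Dworczak \cite{LD} showed that they
can outperform dominant strategies.

Our starting point is the paper of Fiat, Karlin, Koutsoupias and Vidali
\cite{FKKV}. They run a \emph{strongly truthful} mechanism with small
probability, so that large lies become dominated, and apply this to
externalities and to a variant of scheduling. We show that their device is
universal once a message may contain a list of types.

\subsection{A Characterization}

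We prove two general results. Both allow an arbitrarily small probability
of missing the goal.
\begin{enumerate}
\item A goal is implementable in undominated strategies if and only if it
is Bayesian implementable on every finite type space
(Theorem~\ref{thm:main}). No money is needed, and the mechanism is finite.
\item With unrestricted payments, it is enough to consider beliefs that do
not depend on the agent's type. Equivalently, one must satisfy one cycle
monotonicity constraint per agent, with an allocation rule that may depend
on the chosen constraints (Theorem~\ref{thm:money}).
\end{enumerate}
In the Bayesian condition the designer is told all beliefs, tailors the
mechanism to them, and selects the equilibrium. If she can succeed for all
beliefs, then a single mechanism succeeds without any of these advantages.

That Bayesian condition is the notion of robustness of Bergemann and Morris
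\cite{BM}. They proved it equivalent to ex post implementability in
separable environments, which include single-valued goals, and showed that
the equivalence fails in general. For private values,
Theorem~\ref{thm:main} supplies a belief-free equivalent for every closed
convex goal.

\subsection{Scheduling}

For makespan minimization on $n$ unrelated machines \cite{NR}, the best
deterministic truthful ratio is $n$ \cite{CKK}. Recent work shows that
truthfulness in expectation cannot beat $(n+1)/2$ \cite{ACKKS,Li,WXZ}.
Fiat et al.\ observed that undominated strategies give a nearly optimal
makespan if the same job may be assigned repeatedly. We treat the original
problem, in which each job is assigned once. The characterization leads to
a mechanism with ratio $O(n/\log n)$, and also shows that this order cannot
be improved (Theorem~\ref{thm:sched}).

\subsection{The Solution Concept}

There are $n\ge2$ agents and a finite set $A$ of outcomes. Agent $i$ has a
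type $v_i\in T_i\subset\R^A$ and values a lottery $x\in\Delta(A)$ at
$v_i\cdot x$. A \emph{goal} assigns to each type profile $\mathbf v$ a
nonempty closed convex set $F(\mathbf v)\subseteq\Delta(A)$. Examples are
the lotteries over a set of acceptable outcomes, and the lotteries whose
expected cost is within a given factor of the optimum. Put
$F_\delta(\mathbf v)=(1-\delta)F(\mathbf v)+\delta\Delta(A)$.

A mechanism has message sets $S_i$ and selects a lottery $x(s)$. When there
is money, it also charges $p_i(s)\in\R$. The utility of type $v$ of agent
$i$ is $u_v(s)=v\cdot x(s)-p_i(s)$, where $p_i=0$ without money. Following
\cite{BLP,FKKV}, the mechanism \emph{implements $F$ in undominated
strategies} if there are nonempty sets $D_i(v)\subseteq S_i$ such that
\begin{enumerate}
\item $x(s)\in F(\mathbf v)$ whenever $s\in\prod_iD_i(v_i)$, and
\item for each $s_i\notin D_i(v)$, some message in $D_i(v)$ is strictly
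better for type $v$ against every $s_{-i}$.
\end{enumerate}
It \emph{weakly implements} $F$ if the second requirement is relaxed to:
some finitely supported distribution on $D_i(v)$ is at least as good as
$s_i$ against every $s_{-i}$.

Our constructions meet the first definition, and our necessary conditions
hold under the second. For finite mechanisms, the usual definitions (by
weak or strict dominance, pure or mixed) lie between the two. Weak
implementation also includes truthful mechanisms.

\subsection{Sources of the Techniques}

Creating strict incentives with a small probability is a standard idea in
virtual implementation \cite{AM}; see also \cite{NST}. We use the quadratic
form of it from \cite{FKKV}. The minimax duality between dominance and
beliefs is classical \cite{Pea}, and our necessity proofs follow chains of
dominating messages, as in \cite{Yam}. Section~\ref{sec:money} uses
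Rochet's cycle monotonicity \cite{Roc} and the deterministic calibration
method of Kakade and Foster \cite{KF}. Randomly biased auctions for jobs
originate in \cite{NR}, and we round schedules as Shmoys and Tardos do
\cite{ST}.

\section{Dominance and Beliefs}\label{sec:main}

In this section and the next, the sets $T_i$ are finite and distinct types
have distinct preferences. We shift every type so that its coordinates sum
to zero. Without money, we also assume that no type is indifferent among
all outcomes, and scale the types to have Euclidean norm one. Let $V>0$ be
an upper bound on all $\|v\|_\infty$.

\subsection{Correctable Mechanisms}

\begin{definition}
A finite mechanism is \emph{$\eps$-correctable} for $F$ if every message
$s_i$ has a label $\tau(s_i)\in T_i$ and, for each $v\in T_i$, a successor
$s_i\oplus v\in S_i$ with label $v$, such that for all $s$, $i$ and $v$,
\[
x(s)\in F(\tau(s))\qquad\text{and}\qquad
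u_v(s_i\oplus v,s_{-i})\ge u_v(s)-\eps .
\]
\end{definition}

\begin{lemma}\label{lem:te}
Let $0<\delta<1$ and $\kappa=\delta/(2nV|A|)$. An $\eps$-correctable
mechanism can be modified so that $x(s)\in F_\delta(\tau(s))$ and
\begin{equation}\label{eq:margin}
u_v(s_i\oplus v,s_{-i})-u_v(s)\ge\kappa\|v-\tau(s_i)\|_2^2-\eps .
\end{equation}
Hence, if $F$ has an $\eps$-correctable mechanism for every $\eps>0$, then
each $F_\delta$ is implemented in undominated strategies by a finite
mechanism.
\end{lemma}

\begin{proof}
Consider the one-agent mechanism that, on report $w$, selects outcome $a$
with probability $(1+w(a)/V)/|A|$ and charges $\|w\|_2^2/(2V|A|)$. Type $v$
loses exactly $\|v-w\|_2^2/(2V|A|)$ by reporting $w$. Without money the
charge is constant, and we omit it.

Run the given mechanism with probability $1-\delta$. Otherwise run this
strongly truthful mechanism on the label of a uniformly random agent. This
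gives \eqref{eq:margin}. For small $\eps$, the right side is positive
whenever $v\ne\tau(s_i)$, so we can take $D_i(v)=\tau^{-1}(v)$.
\end{proof}

\subsection{The Main Theorem}

A \emph{finite type space} consists of finite sets $\Omega_i$, in which each
$\omega_i$ has a type $\tau(\omega_i)\in T_i$ and a belief
$\mu(\omega_i)\in\Delta(\Omega_{-i})$. No common prior is assumed. The goal
is \emph{Bayesian implementable} on it if there are lotteries
$f(\omega)\in F(\tau(\omega))$ such that, for all $i$, $\omega_i$ and
$\omega_i'$,
\[
\E_{\omega_{-i}\sim\mu(\omega_i)}\,
\tau(\omega_i)\cdot\bigl(f(\omega_i,\omega_{-i})-f(\omega_i',\omega_{-i})\bigr)\ge0 .
\]

\begin{theorem}\label{thm:main}
For mechanisms without money, the following are equivalent.
\begin{enumerate}
\item[(a)] For every $\delta\in(0,1)$, a finite mechanism implements
$F_\delta$ in undominated strategies.
\item[(b)] For every $\delta\in(0,1)$, a mechanism with arbitrary message
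sets weakly implements $F_\delta$.
\item[(c)] $F$ is Bayesian implementable on every finite type space.
\end{enumerate}
\end{theorem}

In the proof, a \emph{word} of agent $i$ is a nonempty sequence of elements
of $T_i$. Its label $\tau$ is its last letter, and $\omega_iv$ is the word
$\omega_i$ followed by $v$. A \emph{tree rule of depth $N$} assigns a
lottery $g(\omega)\in F(\tau(\omega))$ to every profile of words of length
at most $N$, so that
\begin{equation}\label{eq:tree}
v\cdot\bigl(g(\omega_iv,\omega_{-i})-g(\omega_i,\omega_{-i})\bigr)\ge0
\end{equation}
for all $i$, $v$ and $\omega_{-i}$, and all $\omega_i$ of length less than $N$.

\begin{proof}
Clearly (a) implies (b). To see that (a) implies (c), fix a finite type
space and take a mixed equilibrium of the finite game that the mechanism
induces on it. Equilibria do not use strictly dominated messages. By
convexity, the expected outcomes therefore form a Bayesian implementation
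of $F_\delta$. Take a limit point as $\delta\to0$.

We now show that each of (b) and (c) gives tree rules of every depth, and
that these give (a).

\emph{From (b) to tree rules.} Associate a mixed message with every word.
For the one-letter word $v$, take any message in $D_i(v)$. For $\omega_iv$,
take the mixture of $\omega_i$ and replace each message outside $D_i(v)$ by
a mixture on $D_i(v)$ that is at least as good for $v$. The expected
outcomes satisfy \eqref{eq:tree} and lie in $F_\delta(\tau(\omega))$. Again
take a limit point.

\emph{From (c) to tree rules.} The selections $g(\omega)\in
F(\tau(\omega))$ form a compact convex set. Suppose none satisfies
\eqref{eq:tree}. By the minimax theorem, there are weights
$c_i(\omega_iv,\omega_{-i})\ge0$ for which the weighted sum of the left
sides of \eqref{eq:tree} is negative for every selection.

Make the words into a type space, giving $\omega_iv$ the belief
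proportional to $c_i(\omega_iv,\cdot)$. This is well defined because a word
has only one parent. One-letter words, and words with zero total weight,
get arbitrary beliefs. In a Bayesian implementation on this space,
$\omega_iv$ does not gain by reporting $\omega_i$. Its weighted sum is thus
nonnegative, a contradiction.

\emph{From tree rules to (a).} Given a tree rule $g$ of depth $N$, use the
following mechanism.
\begin{itemize}
\item Each agent submits a word $s_i$ of length exactly $N$.
\item Draw independent uniform $\ell_1,\dots,\ell_n\in\{1,\dots,N\}$.
\item Output $g(s_1[\ell_1],\dots,s_n[\ell_n])$, where $s_i[\ell]$ is the
suffix of $s_i$ of length $\ell$.
\end{itemize}
Form $s_i\oplus v$ by deleting the first letter of $s_i$ and appending $v$.
For $\ell<N$, its suffix of length $\ell+1$ is $s_i[\ell]v$. By
\eqref{eq:tree}, this is at least as good for $v$ as $s_i[\ell]$, whatever
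the suffixes of the others. We have paired $N-1$ of the $N$ equally likely
suffixes of the two messages. The remaining pair costs at most $2V/N$. The
mechanism is therefore $(2V/N)$-correctable, and Lemma~\ref{lem:te} applies.
\end{proof}

\noindent\emph{Remarks:}
\begin{itemize}
\item The proof gives a revelation principle. If distinct types are at
distance at least $d$, it suffices to ask each agent for
$O(n|A|/(\delta d^2))$ types. By \cite{Car}, no bound on the number of
messages is possible for exact implementation.
\item Iterated elimination of strictly dominated messages, in finite
mechanisms, achieves nothing more. Bayesian equilibria on every type space
survive the elimination, so (c) remains necessary.
\item Payments from a bounded range can be made part of the outcome, as
lotteries over the extreme payments. Goals may then constrain expected
revenue and utilities.
\end{itemize}

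\section{Mechanisms with Payments}\label{sec:money}

When the goal does not restrict payments, there is a much smaller test. A
\emph{circulation} for agent $i$ is a distribution $\lambda_i$ on
$T_i\times T_i$ whose two marginals are equal. An example is a uniformly
random step of a closed walk on $T_i$. Rochet's theorem \cite{Roc} says
that a one-agent rule $f:T_i\to\Delta(A)$ is truthful for some payments if
and only if $\E_{(v,v')\sim\lambda_i}(v-v')\cdot f(v)\ge0$ for all
circulations $\lambda_i$.

\begin{definition}
A goal satisfies the \emph{cycle condition} if for every profile of
circulations $\lambda=(\lambda_1,\dots,\lambda_n)$ there is a selection
$f^\lambda(\mathbf v)\in F(\mathbf v)$ such that
\begin{equation}\label{eq:cycle}
\E_{(v,v')\sim\lambda_i}\,(v-v')\cdot f^\lambda(v,\mathbf v_{-i})\ge0
\qquad\text{for all $i$ and $\mathbf v_{-i}$.}
\end{equation}
\end{definition}

Truthfulness asks for one selection that works for all $\lambda$. The cycle
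condition exchanges these quantifiers.

\begin{theorem}\label{thm:money}
For mechanisms with money, the following are equivalent.
\begin{enumerate}
\item[(a)] For every $\delta\in(0,1)$, a finite mechanism implements
$F_\delta$ in undominated strategies.
\item[(b)] For every $\delta\in(0,1)$, a mechanism with arbitrary message
sets and bounded payments weakly implements $F_\delta$.
\item[(c)] For all $\mu_1,\dots,\mu_n$ with $\mu_i\in\Delta(T_{-i})$, some
selection from $F$ is Bayesian incentive compatible, with suitable
payments, when every type of agent $i$ has belief $\mu_i$.
\item[(d)] $F$ satisfies the cycle condition.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (a) implies (b).

\emph{(b) implies (d).} For agent $i$, run a stationary Markov chain
$v^0,v^1,\dots$ with $(v^k,v^{k+1})\sim\lambda_i$. Choose $s^0\in D_i(v^0)$.
Draw $s^{k+1}$ from a mixture on $D_i(v^{k+1})$ that is at least as good as
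$s^k$ for type $v^{k+1}$. This process does not depend on $s_{-i}$. For
fixed $s_{-i}$, the numbers $a_k=\E\,u_{v^k}(s^k,s_{-i})$ satisfy
\[
\E\,(v^k-v^{k+1})\cdot x(s^k,s_{-i})\ge a_k-a_{k+1}.
\]
Let $\bar s_i(v)$ be the law of $s^k$ given $v^k=v$, averaged over
$0\le k<N$. For a type of probability zero, use any message in $D_i(v)$.
Given $v^k$, the message $s^k$ is independent of $v^{k+1}$. Summing over
$k$ therefore gives
\[
\E_{\lambda_i}(v-v')\cdot x(\bar s_i(v),s_{-i})\ge-O(1/N),
\]
uniformly in $s_{-i}$, since payments are bounded. So
$x(\bar s_1(v_1),\dots,\bar s_n(v_n))\in F_\delta(\mathbf v)$ satisfies
\eqref{eq:cycle} up to $O(1/N)$. Take limit points as $N\to\infty$ and then
as $\delta\to0$.

\emph{(c) is equivalent to (d).} Write $G_i(f,\lambda_i,\mathbf v_{-i})$
for the left side of \eqref{eq:cycle} with a selection $f$. Assume (d) and
fix the beliefs. The function $\sum_i\E_{\mu_i}G_i$ is bilinear in $f$ and
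$\lambda$. By minimax, one $f$ makes it nonnegative for all $\lambda$.
Taking all circulations but one to be supported on the diagonal shows that
each interim rule satisfies Rochet's condition. This is (c).

Conversely, suppose (d) fails at $\lambda$. By minimax, some nonnegative
combination of the $G_i(f,\lambda_i,\mathbf v_{-i})$ is negative for every
$f$. Normalize the coefficients of each agent to a belief, chosen
arbitrarily if they all vanish. Then (c) fails for these beliefs.

\emph{(d) implies (a).} We construct an $\eps$-correctable mechanism. A
message will be a word, from which the mechanism forecasts a circulation.
Choose $\eps'>0$ and an integer $b$ with $4V\eps'+2V/b\le\eps$.

Fix agent $i$, and let $\mathcal C$ be her compact convex set of
circulations. Take a finite $\Lambda_i\subset\mathcal C$ and a continuous
partition of unity $(\psi_\lambda)_{\lambda\in\Lambda_i}$ on $\mathcal C$
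such that $\psi_\lambda(\phi)>0$ implies $\|\phi-\lambda\|_1\le\eps'$.
Given $e_1,\dots,e_{a-1}\in\mathcal C$, define a forecast $\phi_a$
recursively. Put
\[
R_\lambda^{a-1}=\sum_{a'<a}\psi_\lambda(\phi_{a'})(e_{a'}-\phi_{a'}),
\]
and let $\phi_a$ be a fixed point of the Euclidean projection map
$\phi\mapsto\mathrm{Proj}_{\mathcal C}
(\phi+\sum_\lambda\psi_\lambda(\phi)R^{a-1}_\lambda)$. One exists by
Brouwer's theorem. It satisfies
$\langle\sum_\lambda\psi_\lambda(\phi_a)R^{a-1}_\lambda,e-\phi_a\rangle\le0$
for all $e\in\mathcal C$. Hence $\sum_\lambda\|R_\lambda^a\|_2^2$ grows by
at most $2$ per step. For a large enough integer $c$, every sequence
$e_1,\dots,e_c$ thus satisfies
\begin{equation}\label{eq:calib}
\sum_\lambda\|R^c_\lambda\|_1\le\eps'c .
\end{equation}

The messages of agent $i$ are the words of length at most $bc$, labeled by
their last letter. The successor $s_i\oplus v$ is $s_iv$, unless $s_i$ has
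length $bc$, in which case it is the one-letter word $v$. Cut each word
into blocks of $b$ letters. If block $a$ is complete, let $e_a$ be the
circulation of the closed walk obtained by reading it cyclically. Put
$\phi(s_i)=\phi_a$, where $a$ is the block containing the last letter. The
outcome is
\[
x(s)=\sum_{\lambda\in\prod_i\Lambda_i}
\Bigl(\prod_i\psi_{\lambda_i}(\phi(s_i))\Bigr)f^\lambda(\tau(s))\in F(\tau(s)).
\]

To define payments, fix $i$ and $s_{-i}$, and omit $s_{-i}$ from the
notation. Averaging over the other agents' circulations, we can write
$x(s_i)=\sum_{\lambda\in\Lambda_i}\psi_\lambda(\phi(s_i))g_\lambda(\tau(s_i))$
with lotteries $g_\lambda(v)$. The linear functionals
\[
L_\lambda(e)=\sum_{v,v'}e(v,v')\,(v-v')\cdot g_\lambda(v)
\]
satisfy $|L_\lambda(e)|\le2V\|e\|_1$, and $L_\lambda(\lambda)\ge0$ by
\eqref{eq:cycle}.

Give the arc from $s_i$ to $s_i\oplus v$ the length
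$v\cdot(x(s_i\oplus v)-x(s_i))+\eps$. A directed cycle $(s^k)$ with labels
$(v^k)$ has length
\[
\sum_k\bigl[(v^k-v^{k+1})\cdot x(s^k)+\eps\bigr].
\]
The cycle splits into runs in which a word grows from length $1$ to length
$bc$. Reading a block cyclically alters just one term, by at most $2V$. So
a run contributes at least
\begin{align*}
&b\sum_{a,\lambda}\psi_\lambda(\phi_a)L_\lambda(e_a)-2Vc+\eps bc\\
&\quad=b\sum_\lambda L_\lambda(R^c_\lambda)
+b\sum_{a,\lambda}\psi_\lambda(\phi_a)L_\lambda(\phi_a)-2Vc+\eps bc
\ \ge\ bc\,(\eps-4V\eps'-2V/b)\ \ge\ 0 .
\end{align*}
Here we used \eqref{eq:calib}, and that $L_\lambda(\phi_a)\ge-2V\eps'$
whenever $\psi_\lambda(\phi_a)>0$.

There is no negative cycle, so we may let $p_i(s_i,s_{-i})$ be the minimum
length of a walk ending at $s_i$. Along an arc, this payment rises by at
most the length of the arc. That is exactly $\eps$-correctability, and
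Lemma~\ref{lem:te} gives (a).
\end{proof}

\noindent\emph{Remarks:}
\begin{itemize}
\item For rational types and goals given by rational polytopes, (d) is a
first-order sentence over the reals. Hence (a) is decidable.
\item Our mechanisms have bounded utilities and a positive margin of
dominance. They therefore resist externalities in the sense that the same
messages stay dominated when agent $i$ maximizes
$u_i+\sum_{j\ne i}\gamma_{ij}u_j$, as in \cite{FKKV}, provided the
$|\gamma_{ij}|$ are below a threshold depending on the mechanism.
\end{itemize}

\section{Scheduling Unrelated Machines}

Machine $i$ privately knows its cost $t_{ij}>0$ for each of $m$ jobs. An
outcome assigns every job to one machine, and a machine's value is minus
its load. Let $\OPT(t)$ be the minimum makespan. The goal \emph{ratio
$\rho$} consists of the lotteries with expected makespan at most
$\rho\,\OPT(t)$. If $x_{ij}$ is the probability that $i$ receives $j$, then
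\eqref{eq:cycle} reads
\begin{equation}\label{eq:cost}
\E_{(t_i,t_i')\sim\lambda_i}\,(t_i'-t_i)\cdot x_i(t_i,t_{-i})\ge0 .
\end{equation}

\begin{theorem}\label{thm:sched}
There is an absolute constant $C$ such that, for all $n\ge2$, $m$ and $H$,
a finite mechanism implements ratio $Cn/\log n$ in undominated strategies
for all real costs in $[1,H]$.

Conversely, for $m=2^n-n-1$ and $H=8n4^n$, a mechanism with bounded
payments can weakly implement ratio $\rho$ only if
$\rho\ge(n-1)/(10\log_2n+35)$.
\end{theorem}

\subsection{The Mechanism}

To satisfy \eqref{eq:cost}, we compare each machine's allocation with a
truthful one-agent rule. A machine may receive more of a job whose cost is
expected to rise, and less of a job whose cost is expected to fall. The
next proposition, proved in the appendix, shows that this freedom is
enough. The one-agent rules need not add up to a schedule.

\begin{proposition}\label{prop:sand}
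For sufficiently large $n$ and every $m$, there are numbers
$U_k(t;\sigma_{-k})$ and vectors $y_k(t;\sigma_{-k})\in\R^m$, defined for
positive cost matrices $t$ and sign matrices $\sigma\in\{+,-\}^{n\times m}$,
with the following properties.
\begin{enumerate}
\item For all $t_k'$,\quad
$U_k(t_k',t_{-k};\sigma_{-k})-U_k(t;\sigma_{-k})\le(t_k'-t_k)\cdot y_k(t;\sigma_{-k})$.
\item For every $(t,\sigma)$, some lottery with expected makespan
$O(n/\log n)\OPT(t)$ has $x_{kj}\ge y_{kj}$ whenever $\sigma_{kj}=+$, and
$x_{kj}\le y_{kj}$ whenever $\sigma_{kj}=-$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:sched}]
First take finite type sets and fix circulations. Let
$d_i(t_i)=\E_{\lambda_i}[t_i'-t_i\mid t_i]$, with $d_i=0$ at types of
probability zero. Let $\sigma_{ij}$ be $+$ if $d_{ij}(t_i)\ge0$ and $-$
otherwise. At each profile, select the lottery of
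Proposition~\ref{prop:sand}. Fixing $t_{-i}$ also fixes $\sigma_{-i}$, so
\[
\E\,(t_i'-t_i)\cdot x_i=\E\,d_i\cdot x_i\ge\E\,d_i\cdot y_i
\ge\E\bigl[U_i(t_i')-U_i(t_i)\bigr]=0 .
\]
Thus some ratio $\rho=O(n/\log n)$ satisfies the cycle condition on every
finite domain. For bounded $n$, the same follows from VCG.

To handle all costs in $[1,H]$, take $V=mH$ and $\delta=1/(2mH)$. This
fixes $\kappa$ in Lemma~\ref{lem:te}. Choose $h\in(0,1/4]$ and $\eps>0$
with $\eps+2mh<\kappa/64$, and take a grid of mesh at most $h$ in
$[1,H]^m$. The proof of Theorem~\ref{thm:money} gives an
$\eps$-correctable mechanism on the grid, to which we apply
Lemma~\ref{lem:te}.

Let $D_i(t_i)$ consist of the messages whose label is within $1/2$ of $t_i$
in every coordinate. Let $\hat t_i$ be a grid point within $h$ of $t_i$. If
$s_i\notin D_i(t_i)$, its label differs from $\hat t_i$ by at least $1/4$
on some job. Comparing an outcome that gives $i$ only this job with one
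that gives $i$ nothing shows that the two valuations are at distance at
least $1/8$. By \eqref{eq:margin}, type $t_i$ gains at least
$\kappa/64-\eps-2mh>0$ by switching to $s_i\oplus\hat t_i\in D_i(t_i)$.

Labels in $D_i(t_i)$ lie between $t_i/2$ and $3t_i/2$. Truth extraction
adds at most $\delta mH\le\OPT(t)$ to the expected makespan. The ratio is
therefore at most $3\rho+1$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:sched}]
We may assume $\rho\le n$. Let $\eps=4^{-n}$, and let $B\in[4n,8n)$ be a
power of two. We use costs in $[\eps,B]$, which scale into $[1,H]$. There
is one job for each set $S\subseteq[n]$ with $|S|\ge2$. Machine $i$ always
has cost $B$ for $S\not\ni i$. On the jobs $S\ni i$ it has two kinds of
types.
\begin{itemize}
\item At \emph{level} $\ell\in\{0,\dots,n\}$, its cost is $\eps$, $1$ or
$B$ according as $|S|-1$ is less than, equal to, or greater than $\ell$.
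\item At the \emph{flat type} $z\in\{\eps,2\eps,4\eps,\dots,B\}$, all these
costs are $z$.
\end{itemize}
Level $n$ is the flat type $\eps$, and level $0$ is the flat type $B$. Let
$\lambda_i$ be the circulation of the closed walk that visits levels
$0,1,\dots,n$ and returns through the flat types by doubling. By
Theorem~\ref{thm:money}, some rule $x$ with ratio $\rho$ satisfies
\eqref{eq:cost}.

Call $(i,t_{-i})$ a \emph{line} if the other machines occupy the levels
$1,\dots,n-1$, one each. On a line, let $S_\ell$ consist of $i$ and the
machines at levels $1,\dots,\ell$. Every other job $S$ contains a machine
other than $i$ at level at least $|S|$, for which it costs $\eps$. We can
give each $S_\ell$ to the machine at level $\ell$, or give all of them to
$i$. Hence $\OPT\le2$ throughout the line, and
$\OPT\le2^{-n}+\min(1,nz)$ when $i$ has flat type $z$.

In the sum over the walk, the step from $z$ to $2z$ contributes at most the
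expected load of $i$. Steps between levels only lower costs, and the step
out of level $\ell$ lowers the cost of $S_\ell$ by $1-\eps$. So
\eqref{eq:cost} gives
\begin{equation}\label{eq:line}
(1-\eps)\sum_{\ell=1}^{n-1}x_{i,S_\ell}(\text{level }\ell,\,t_{-i})
\le\rho\sum_{z<B}\bigl(2^{-n}+\min(1,nz)\bigr)\le\rho\,(2\log_2n+7).
\end{equation}

At a profile on the left, $i$ shares level $\ell$ with one machine $k$.
This profile lies on exactly two lines, those of $i$ and of $k$, and
$S_\ell$ is the same job for both. It costs $B$ on all other machines, so
it goes to $i$ or $k$ with probability at least $1-2\rho/B\ge1/2$. Averaged
over all lines, the left side of \eqref{eq:line} is thus at least
$(1-\eps)(n-1)/4\ge(n-1)/5$.
\end{proof}

\section{Discussion}

The two characterizations replace a search over message spaces by a
question about direct mechanisms. They rely on randomization and on a small
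probability of error. What can be said about exact or deterministic
implementation? In particular, the best deterministic ratio for weak
implementation of scheduling lies between $\Omega(n/\log n)$ and $n$. Where?

Our mechanisms have long messages and possibly large payments, and we make
no claim of computational efficiency. Can the ratio $O(n/\log n)$ be
reached in polynomial time? Are there natural problems where the cycle
condition improves on truthfulness by a polynomial factor?

\appendix
\section{Proof of Proposition~\ref{prop:sand}}

Each machine is offered a random price for each job, computed from weighted
costs of the other machines. A machine may replace its prices by a
mean-preserving spread of them, at a small penalty. Overloaded machines
choose to do so, and this cuts their load by a factor of order $\log n$.
The weights let every machine anticipate these choices, erring in the
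direction that the signs permit.

\subsection{The setting}

Let $c>0$ be a small absolute constant, let $n$ be large, and put
\[
W=c\ln n\ge16,\qquad \Xi=n^{0.02},\qquad r=\Xi^2,\qquad
\eta=n^{-0.7},\qquad R=n^{0.8}.
\]
Write $a\lesssim b$ if $a\le e^{O(W)}b$, with an absolute constant in the
exponent, and $a\approx b$ if $a\lesssim b\lesssim a$. We use finitely many
such estimates, and choose $c$ so that every hidden factor is at most
$n^{1/200}$.

Independently for each machine $l$, draw a pair $(\xi_l,\zeta_l)$ as
follows. First, $\Pr[\xi_l\le s]=s^3$ on $[0,1]$. Then, with probability
$\min(1,W\xi_l)$, let $\zeta_l$ be an independent copy of
$\zeta^*=W\max(u,e^{1-W})$, where $u$ is uniform on $[0,1]$. Otherwise let
$\zeta_l=1$. We have $\zeta^*\in[e^{-W},W]$, $\E[1/\zeta^*]=1$ and
$\Pr[\zeta^*\le s]\le s/W$. Since $\E[1/\xi_l]=3/2$,
\begin{equation}\label{eq:tail}
\Pr[\xi_l\zeta_l\le s]\le\frac{3s}{2W}+\min(s,1/W)^3\le\frac{2s}W .
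\end{equation}

For a cost matrix $t$, we use the following notation.
\begin{itemize}
\item $t_j^*=\min_lt_{lj}$. Thus $t^*_j\le\OPT$ and $\sum_jt^*_j\le n\OPT$.
\item $\pi_{lj}=\min_{h\ne l}\xi_ht_{hj}$. The \emph{mass} of job $j$ on
machine $l$ is
\[
m_{lj}=t_{lj}\,\E\min(1,\pi_{lj}/t_{lj})^4
=\tfrac43\,\E\bigl[\xi_lt_{lj}\one\{\xi_lt_{lj}<\pi_{lj}\}\bigr]>0 .
\]
The second formula gives $\sum_lm_{lj}\le t_j^*$. Put
$m_l(J)=\sum_{j\in J}m_{lj}$ and $M_l=\sum_jm_{lj}$.
\item Job $j$ is \emph{contested} for $l$ if $t_{hj}\le\Xi t_{lj}$ for some
$h\ne l$. Let $K_l$ be the mass on $l$ of these jobs.
\item $P_l=\{j:\sigma_{lj}=+\}$. For $k\ne l$, let $C_l^k$ consist of the
$j\in P_l$ with $t_{hj}\le\Xi t_{lj}$ for some $h\notin\{k,l\}$. Let
$Z_l^k=P_l\setminus C_l^k$.
\end{itemize}
An optimal schedule either puts a job of $Z_l^k$ on $k$ or $l$, or spends
at least $\Xi t_j^*$ on it. The same holds for the uncontested jobs of $l$.
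Therefore
\begin{equation}\label{eq:private}
m_l(Z_l^k)\le3n\OPT/\Xi,\qquad M_l-K_l\le3n\OPT/\Xi .
\end{equation}

\subsection{The one-agent rules}

Fix a machine $k$. Its rule has three parameters.
\begin{itemize}
\item A \emph{mode}, which is either \emph{light}, or \emph{heavy} with an
exempt set $X\subseteq[n]$ of size at most $r+1$. In the light mode, put
$\omega_k=1$ and $\chi_l=1$ for all $l$. In a heavy mode, put
$\omega_k=\zeta_k$, $\chi_l=1$ for $l\in X$, and $\chi_l=1+\eta$ for
$l\notin X$.
\item A point $z=(\alpha_l,\beta_l,\gamma_l)_{l\ne k}$ of the convex set
$Q$ defined by
\[
\alpha_l,\beta_l,\gamma_l\in[0,1],\qquad
\sum_l(\alpha_l^2+\gamma_l^2)\le r,\qquad\sum_l\beta_l\le R .
\]
\item A set $Y\subseteq[n]\setminus\{k\}$. For $l\notin Y$, put
$\theta_{lj}=1$ on $P_l$. For $l\in Y$, put $\theta_{lj}=2$ on $C_l^k$ and
$\theta_{lj}=0$ on $Z_l^k$.
\end{itemize}
For $l\ne k$, define the weights
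\[
w^k_{lj}=
\begin{cases}
\chi_l\,(1+\gamma_l+W\beta_l)&\text{if }\sigma_{lj}=-,\\[2pt]
\chi_l\,\bigl[(1+\beta_l+\gamma_l)\min(1,\zeta_l)+\theta_{lj}\alpha_l\zeta_l\bigr]/8
&\text{if }\sigma_{lj}=+ .
\end{cases}
\]
All weights, including $\omega_k$, lie in $[e^{-W}/8,4W]$. Their ratios are
at most $\Gamma=32We^W$. Put
\[
q_{kj}=\min_{l\ne k}\xi_lw^k_{lj}t_{lj},\qquad
\Phi_k=\sum_j\E\min\Bigl(t_{kj},\frac{q_{kj}}{\xi_k\omega_k}\Bigr),\qquad
U_k=\min_{\text{mode}}\ \max_{z\in Q}\ \min_Y\ \Phi_k .
\]
None of these depends on $\sigma_k$, and the sets $C_l^k$ and $Z_l^k$ do
not depend on $t_k$. For a fixed mode and $Y$, the function $\Phi_k$ is an
expectation of minima of affine functions of $(t_k,z)$, so it is jointly
concave. It is differentiable because ties have probability zero.

As a function of $(t,\sigma_{-k})$, fix a minimizing mode and a maximizer
$z^k=(\alpha^k,\beta^k,\gamma^k)$ for it. Call $k$ light or heavy
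accordingly. By first-order optimality, there is a random set $Y_k$,
supported on the minimizing sets at $z^k$, such that the averaged gradient
\[
(y_k,g)=\E_{Y_k}\nabla_{(t_k,z)}\Phi_k
\]
satisfies $g\cdot(z-z^k)\le0$ on $Q$. By concavity, in the chosen mode,
\[
\min_Y\Phi_k(t_k',z)\le U_k(t)+y_k\cdot(t_k'-t_k)
\qquad\text{for all $t_k'$ and $z\in Q$.}
\]
This proves the first part of the proposition.

Draw the sets $Y_k$ independently of the noise, and say that $k$
\emph{claims} $j$ if $\xi_k\omega_kt_{kj}<q_{kj}$. Then $y_{kj}$ is the
probability that $k$ claims $j$.

\subsection{The rules are consistent}

\begin{lemma}\label{lem:sens}
Suppose $w^k_{lj}$ increases at a random rate $\varrho\approx a$, where $a$
is deterministic, and all weights lie in $[e^{-W}/8,4W]$. Then $\Phi_k$
increases at a rate $\approx a\,m_{lj}$.
\end{lemma}

\begin{proof}
The rate is $\E[\varrho\,\xi_lt_{lj}\one_{\mathcal E}/(\xi_k\omega_k)]$,
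where $\mathcal E$ is the event that $l$ attains $q_{kj}$ and
$q_{kj}<\xi_k\omega_kt_{kj}$. We have
\[
\{\xi_lt_{lj}<\pi_{lj}/\Gamma\}\subseteq\mathcal E
\subseteq\{\xi_lt_{lj}\le\Gamma\pi_{lj}\}.
\]
Scaling $\pi_{lj}$ by $\Gamma^{\pm1}$ changes $m_{lj}$ by a factor of at
most $\Gamma^4$. The lower bound follows from $1/\xi_k\ge1$. For the upper
bound, the indicator of the largest event is nondecreasing in $\xi_k$, so
it is negatively correlated with $1/\xi_k$. We may therefore replace
$1/\xi_k$ by its mean $3/2$.
\end{proof}

\begin{lemma}\label{lem:mode}
Put $M(X,k)=\sum_{l\notin X\cup\{k\}}M_l$. If $k$ is light, then
$K_k\lesssim\Xi^7\eta\,M(X,k)$ for every $X$ with $|X|\le r+1$. If $k$ is
heavy with exempt set $X$, then $\eta\,M(X,k)\lesssim M_k$.
\end{lemma}

\begin{proof}
Fix $z$ and $Y$, and pass from the light mode to a heavy mode in two steps.
First replace $\omega_k=1$ by $\zeta_k$, and let $\Delta$ be the decrease
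in $\Phi_k$. Then raise the $\chi_l$. By Lemma~\ref{lem:sens}, this
increases $\Phi_k$ by $\approx\eta M(X,k)$. It suffices to prove that
\[
\Xi^{-7}K_k\lesssim\Delta\lesssim M_k ,
\]
since bounds that are uniform in $z$ and $Y$ pass through the maximum and
the minimum.

Let $\varphi(s)=\min(s,1)-\E\min(s,1/\zeta^*)$. Since $\E[1/\zeta^*]=1$, we
have $0\le\varphi(s)\le s$, and $\varphi(s)=0$ for $s\ge e^W$. For
$s\in[1/2,1]$ we have $\E\min(s,1/\zeta^*)\le(1+\ln W)/W\le1/4$, so
$\varphi(s)\ge s/2$. Dropping the indices $k$ and $j$, the contribution of
job $j$ to $\Delta$ is
\[
\Delta_j=t\;\E\Bigl[\min(1,W\xi)\,\frac{\varphi(\xi t/q)}{\xi t/q}\Bigr]\ge0 .
\]
Here $q$ is independent of $\xi$, and $\pi/\Gamma\le q\le\Gamma\pi$. Hence
$\Delta_j\le W\,\E[\xi t\one\{\xi t\le e^Wq\}]\lesssim m_{kj}$. In the
other direction,
\[
\Delta_j\ge\tfrac12\E\bigl[\xi t\one\{q/2\le\xi t\le q\}\bigr]
\gtrsim t\,\E\bigl[(\pi/t)^4\one\{\pi\le t/\Gamma\}\bigr].
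\]
Suppose $t_{hj}\le\Xi t$ for some $h\ne k$, and put $a=1/(\Gamma\Xi)$. The
event $\xi_h\le a$ has probability $a^3$ and implies $\pi\le t/\Gamma$.
Conditioning on it has the same effect as multiplying $\xi_h$ by $a$, which
multiplies $\pi$ by at least $a$. So
$\Delta_j\gtrsim a^7t\,\E(\pi/t)^4\gtrsim\Xi^{-7}m_{kj}$ for contested jobs.
\end{proof}

\begin{lemma}\label{lem:view}
For all $k\ne l$:
\begin{enumerate}
\item[(i)] If $l$ is heavy, then $\beta^k_l=1$.
\item[(ii)] If $l$ is light, then $\alpha^k_l\le1/W$.
\item[(iii)] Either $m_l(P_l)\lesssim n\OPT/\Xi$, or $\alpha^k_l=1$ and
$l\notin Y_k$ with probability one.
\end{enumerate}
\end{lemma}

\begin{proof}
Omit the superscript $k$. By Lemma~\ref{lem:sens}, the coordinates of $g$
satisfy
\begin{equation}\label{eq:grad}
g(\beta_h)\approx g(\gamma_h)\approx M_h,\qquad
g(\alpha_h)\approx m_h(C_h)+\Pr[h\notin Y_k]\,m_h(Z_h).
\end{equation}
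Recall that $z^k$ maximizes $g\cdot z$ on $Q$.

(i) Suppose $l$ is heavy with exempt set $X$, and $\beta_l<1$. Then
$\sum_h\beta_h=R$, and every $h$ with $\beta_h>0$ has
$g(\beta_h)\ge g(\beta_l)$, so $M_h\gtrsim M_l$. At least $R-r-2$ such
machines lie outside $X\cup\{l\}$. Lemma~\ref{lem:mode} gives
$\eta(R-r-2)\lesssim1$. This is false, since $\eta R=n^{0.1}$.

For the other parts we need two facts. First, let $\nu\ge0$ be the Lagrange
multiplier of the constraint $\frac12\sum(\alpha_h^2+\gamma_h^2)\le r/2$.
Every coordinate $a$ of $(\alpha,\gamma)$ satisfies $g(a)\ge\nu a$, with
equality if $a<1$. If $\nu>0$ the constraint is tight, so
$\nu\sqrt r\le\|g\|_2\lesssim n\OPT$. Thus $\nu\lesssim n\OPT/\Xi$.

Second, adding $l$ to $Y$ lowers its weights on $Z_l$ and raises them on
$C_l$. By Lemma~\ref{lem:sens}, the first change decreases $\Phi_k$ by
$\approx\alpha_lm_l(Z_l)$, and the second increases it by
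$\approx\alpha_lm_l(C_l)$. If $\alpha_l>0$, every minimizing $Y$ therefore
satisfies
\begin{equation}\label{eq:switch}
l\notin Y\ \Rightarrow\ m_l(Z_l)\lesssim m_l(C_l),\qquad
l\in Y\ \Rightarrow\ m_l(C_l)\lesssim m_l(Z_l).
\end{equation}

(ii) Suppose $l$ is light and $\alpha_l>1/W$. By \eqref{eq:grad} and
\eqref{eq:switch}, $\nu\le Wg(\alpha_l)\lesssim m_l(C_l)\le K_l$. The set
$X=\{k\}\cup\{h:\gamma_h=1\}$ has at most $r+1$ elements, and
$M_h\lesssim\nu\gamma_h$ for $h\notin X$. By Cauchy--Schwarz and
Lemma~\ref{lem:mode},
\[
M(X,l)\lesssim\nu\sqrt{nr}\lesssim\sqrt{nr}\,K_l
\lesssim\sqrt{nr}\,\Xi^7\eta\,M(X,l)=n^{-0.04}M(X,l).
\]
This contradicts $M(X,l)>0$.

(iii) If $\alpha_l<1$, then
$m_l(C_l)\lesssim g(\alpha_l)\le\nu\lesssim n\OPT/\Xi$. If $\alpha_l=1$ and
$l\in Y_k$ with positive probability, then $m_l(C_l)\lesssim m_l(Z_l)$ by
\eqref{eq:switch}. In both cases \eqref{eq:private} finishes the proof.
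\end{proof}

\subsection{The schedule}

Parts (i) and (ii) of Lemma~\ref{lem:view}, together with $\zeta_l\le W$
and $5(1+\eta)\le8$, give
\begin{equation}\label{eq:order}
w^k_{lj}\ge\omega_l\ \text{ if }\sigma_{lj}=-,\qquad
w^k_{lj}\le\omega_l\ \text{ if }\sigma_{lj}=+ .
\end{equation}
Fix a job $j$. Call a machine positive or negative according to its sign
for $j$, and call $b_l=\xi_l\omega_lt_{lj}$ its \emph{bid}. We ignore ties.
By \eqref{eq:order}, a positive machine that claims $j$ has a lower bid
than every other positive machine. So at most one positive machine claims
$j$. Assign the job as follows.
\begin{itemize}
\item If a positive machine claims $j$, it receives $j$.
\item Otherwise, let $k$ be the lowest bidder. If $k$ is positive or claims
$j$, then $k$ receives $j$.
\item Otherwise, some $l\ne k$ has $\xi_lw^k_{lj}t_{lj}\le b_k<b_l$. By
\eqref{eq:order}, $l$ is positive. It receives $j$.
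\end{itemize}
A positive machine receives whatever it claims, and a negative machine
receives only what it claims. Hence the assignment probabilities $x_{lj}$
compare with $y_{lj}$ as the proposition requires.

\begin{lemma}\label{lem:load}
Every machine has $\sum_jt_{lj}x_{lj}=O(n/W)\OPT$.
\end{lemma}

\begin{proof}
In each of the three cases, the recipient $l$ has
$\xi_lt_{lj}\le\Gamma\pi_{lj}$. Thus
\begin{equation}\label{eq:share}
x_{lj}\lesssim\E\min(1,\pi_{lj}/t_{lj})^3 .
\end{equation}
With $a=\min(1,\pi_{lj}/t_{lj})$, we have $t_{lj}a\le t_j^*$ and
$t_{lj}a^3=(t_{lj}a^4)^{2/3}(t_{lj}a)^{1/3}$. By H\"older's inequality, the
expected load of $l$ from a set $J$ of jobs is
$\lesssim m_l(J)^{2/3}(n\OPT)^{1/3}$. Call $J$ \emph{small} if
$m_l(J)\lesssim n\OPT/\Xi$. A small set contributes at most
$n^{1/200}\,\Xi^{-2/3}\,n\OPT=o(n/W)\OPT$.

If $l$ is light, Lemma~\ref{lem:mode} gives
$K_l\lesssim\Xi^7\eta\,n\OPT\le n\OPT/\Xi$. By \eqref{eq:private}, the set
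of all jobs is then small.

Let $l$ be heavy. For $h\ne l$, put $a_h=8(1+W\alpha^l_h+W\beta^l_h)$. Then
$w^l_{hj}\le a_h$, and $8\omega_h\le a_h$ by Lemma~\ref{lem:view}(i). Also
$\sum_ha_h\le8(n+W\sqrt{nr}+WR)\le16n$. We claim that, outside a small set,
$l$ receives $j$ only if
\begin{equation}\label{eq:heavy}
\xi_l\zeta_lt_{lj}\le a_ht_{hj}\qquad\text{for all }h\ne l .
\end{equation}
This is immediate if $l$ claims $j$ or is the lowest bidder. The third case
occurs only for $j\in P_l$. If $P_l$ is not small,
Lemma~\ref{lem:view}(iii) gives $w^k_{lj}\ge\zeta_l/8$ for every $k\ne l$.
Then $\xi_l\zeta_lt_{lj}\le8b_k\le8b_h\le a_ht_{hj}$, as claimed.

Fix an optimal schedule. The jobs that it puts on $l$ contribute at most
$\OPT$. By \eqref{eq:tail} and \eqref{eq:heavy}, any remaining job outside
the small set contributes at most $2a_ht_{hj}/W$, where $h$ is its machine
in that schedule. These terms sum to at most $32n\OPT/W$.
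\end{proof}

It remains to correlate the jobs, keeping the probabilities $x_{lj}$, so
that the expected \emph{maximum} load is small. We use the rounding of
\cite{ST}. On each machine, pour the fractions $x_{lj}$ into slots of
capacity one, in order of decreasing cost. This gives a fractional matching
of jobs to slots that covers every job, and it is a convex combination of
integral matchings that cover every job. Draw one of these.

A job in any slot but the first costs at most the average cost in the
preceding slot, which is full. So the makespan is at most
$\max_l\sum_jt_{lj}x_{lj}$ plus the largest cost of an assigned job. Put
$L=n^{2/3}\OPT$. If $t_{lj}>L$, then $\pi_{lj}\le t_j^*$, and
\eqref{eq:share} gives $t_{lj}x_{lj}\lesssim(t_j^*)^3/L^2$. The expected
largest cost is therefore at most
\[
L+\sum_{l,j:\,t_{lj}>L}t_{lj}x_{lj}\ \lesssim\ L+\frac{n^2\OPT^3}{L^2}=2L .
\]
By Lemma~\ref{lem:load}, the expected makespan is
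$O(n/W)\OPT=O(n/\log n)\OPT$. This proves
Proposition~\ref{prop:sand}.\qed

\end{document}
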